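# Barrier methods for Kleinian groups of small critical exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We place a point charge at each point of an orbit of a discrete isometry group and use the level sets of the resulting potential as barriers. This shows, in every dimension, that a finitely generated Kleinian group with critical exponent $\delta<1$ is geometrically finite, which answers a question of Kapovich. The same barriers prove Kapovich's conjectured bound $\delta+1$ for the relative cohomological dimension. They also prove the conjecture of Dey and Kapovich that quotients of the complex ball with $\delta<2$ are Stein.

**Contents.** 1. Introduction. 2. The orbital potential. 3. Barriers and the thin part. 4. Barriers for groups of small critical exponent.

## 1. Introduction

Let $H$ be a Hadamard manifold with $-\kappa^2\le\sec\le-1$, and let $\Gamma$ be a discrete group of isometries of $H$. Its critical exponent is
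$$\delta=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}<\infty\Big\},$$
where $o\in H$ is any point. When $H$ is the real hyperbolic space $\mathbb H^n$, the group is called Kleinian. It is *geometrically finite* if every limit point is conical or bounded parabolic [Bow].

In $\mathbb H^3$, Bishop and Jones [BJ] proved that a finitely generated, geometrically infinite group has a limit set of dimension $2$. The three-dimensional tools fail for $n\ge4$, where even Ahlfors' finiteness theorem is false [KP]. Kapovich [Kap] showed in all dimensions that the homological dimension of $\Gamma$, relative to its cusps of higher rank, is at most $\delta+1$. He conjectured the same bound for the cohomological dimension of finitely generated groups. He also asked whether such groups are geometrically finite when $\delta<1$.

A function is *strictly $k$-convex* if its Hessian has positive trace on every tangent $k$-plane [HL]. The sublevel sets of such a function are barriers for minimal $k$-submanifolds. Trinca [Tri] used $k$-convex barriers to confine compact minimal submanifolds in Gibbons–Hawking spaces. There the geometry is governed by a potential of finitely many point charges, and convexity is checked by estimating the contributions of the charges.

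In this paper we also use $k$-convexity, for a potential of the infinitely many charges of an orbit $\Gamma o$. The barriers need not be compact in $H/\Gamma$, and the main task is to describe how they fail to be.

### Main results

Liu and Wang [LW] proved that a finitely generated torsion-free group is convex cocompact if $\delta<D(n,\kappa)$, for a small constant $D(n,\kappa)<1/2$. We answer Kapovich's question in the full range, and also in variable curvature.

**Theorem 1.1.** *Let $\Gamma$ be a finitely generated, torsion-free, discrete group of isometries of $H$. If $\delta<1$, then $\Gamma$ is geometrically finite. If $\delta<1/2$, then $\Gamma$ is convex cocompact. For $H=\mathbb H^n$, the group may have torsion.*

The constant $1/2$ is optimal, since it is the exponent of a cyclic parabolic group.

The cohomological bound was known for pairs of finite type [Kap]. Connell, McReynolds and Wang [CMW] proved it under additional geometric hypotheses. We need no finiteness assumption.

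**Theorem 1.2.** *Let $\Gamma$ be a torsion-free Kleinian group. Let $\Pi$ be a set of representatives for the conjugacy classes of its maximal parabolic subgroups of rank at least $2$. Then*
$$\operatorname{cd}(\Gamma,\Pi)\le\delta+1 .$$
*If $\delta<1$, then $\Gamma$ is free.*

Next, normalize the complex hyperbolic space $\mathbb H^n_{\mathbb C}$ by $-4\le\sec\le-1$. Dey and Kapovich [DK] proved that convex cocompact quotients with $\delta<2$ are Stein, and conjectured this for all discrete torsion-free groups. Sarem [Sar] proved the parabolic and the geometrically finite cases.

**Theorem 1.3.** *If $\Gamma<\mathrm{PU}(n,1)$ is discrete and torsion-free, with $\delta<2$, then $\mathbb H^n_{\mathbb C}/\Gamma$ is Stein.*

This is sharp, because a cocompact group of a complex geodesic has $\delta=2$.

All three theorems come from a property of the function
$$f=-\frac1s\log\sum_{p\in\Gamma o}\cosh^{-s}d(\cdot,p),\qquad s>\delta. \tag{1}$$
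We say that a function *exhausts* a closed set if its sublevel sets in that set are compact.

**Theorem 1.4.** *Let $\Gamma$ be discrete and torsion-free, and let $X=H/\Gamma$. There are disjoint open sets $R_i\subset X$ such that each $R_i$ lifts to the cover of $X$ defined by an elementary subgroup, and $f$ exhausts $X\setminus\bigcup_iR_i$.*

The Hessian estimate for $f$ goes back to the natural maps of Besson, Courtois and Gallot [BCG]. For the analogous function built from a Patterson–Sullivan density, the gradient flow and its contraction of volumes were introduced in [CMW], and plurisubharmonicity is used in [Sar]. A linear isoperimetric inequality for $\delta<1$ appears in [LW]. The new ingredients here are Theorem 1.4, which uses an exponent strictly larger than $\delta$, and the quasiconvexity statement in Proposition 4.2.

We do not treat Kapovich's further conjecture on the case of equality in Theorem 1.2.

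## 2. The orbital potential

From now on $\Gamma$ is discrete and torsion-free, $X=H/\Gamma$, and $g$ is the metric. We use the same symbol for an invariant function on $H$ and for the induced function on $X$.

### 2.1. Construction

Fix $s>\delta$. For $p\in\Gamma o$, put
$$\rho_p=\log\cosh d(\cdot,p),\qquad P=\sum_pe^{-s\rho_p},\qquad m_p=e^{-s\rho_p}/P .$$
Thus $f=-s^{-1}\log P$ and $\sum_pm_p=1$. By Hessian comparison,
$$|d\rho_p|=\tanh d(\cdot,p),\qquad g-d\rho_p^2\le\operatorname{Hess}\rho_p\le\kappa g .$$
Hence the series converges locally in $C^2$. In real and complex hyperbolic space, the explicit formula for the distance shows that it converges locally in $C^\infty$.

Differentiating gives
$$df=\sum_pm_p\,d\rho_p,\qquad \operatorname{Hess}f=\sum_pm_p\operatorname{Hess}\rho_p-sQ, \tag{2}$$
where
$$Q=\sum_pm_p\,d\rho_p^2-df^2\ge0,\qquad \operatorname{Tr}Q\le1-|df|^2 .$$

**Lemma 2.1.** *Let $\Lambda=\kappa+s$.*

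1. *We have $|df|<1$ and $\|\operatorname{Hess}f\|\le\Lambda$.*
2. *We have $\operatorname{Hess}f\ge g-df^2-(1+s)Q$. In particular, $\operatorname{Tr}_W\operatorname{Hess}f\ge k-1-s$ on every $k$-plane $W$.*
3. *In $\mathbb H^n_{\mathbb C}$, we have $\operatorname{Tr}_W\operatorname{Hess}f\ge2-s$ on every complex line $W$.*
4. *There are $\theta\in(0,1)$ and $C$ such that $f(x)\ge-\theta\,d(x,\Gamma o)-C$ for all $x$.*

*Proof.* The first two claims follow from (2) and the bounds on $\rho_p$.

In $\mathbb H^n_{\mathbb C}$, the function $\rho_p$ is a Kähler potential, and its Hessian has trace $2$ on every complex line. This gives the third claim.

For the last one, choose $s_0$ with $\max(\delta,s/2)<s_0<s$. Let $p_0$ be an orbit point closest to $x$, at distance $r$. Every $p\in\Gamma o$ satisfies $d(x,p)\ge r$ and $d(x,p)\ge d(p_0,p)-r$. Therefore
$$P(x)\le2^se^{-(s-s_0)r}\,e^{s_0r}\sum_pe^{-s_0d(p_0,p)} .$$
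The last sum is finite and independent of $p_0$. We take $\theta=(2s_0-s)/s$. ∎

We denote by $\Phi_t$ the flow of $-\nabla f$ on $H$. It is complete, of class $C^1$ and $\Gamma$-equivariant, and its speed is less than $1$.

### 2.2. Examples

We recall some standard facts from [Bow]. The fixed set $\xi\subset\partial H$ of a non-trivial element of $\Gamma$ consists of one or two points. Its stabilizer $\Gamma_\xi$ is a maximal elementary subgroup, either parabolic or infinite cyclic and loxodromic. Every non-trivial element of $\Gamma_\xi$ has fixed set $\xi$.

We need exhaustions of the manifolds $Y_\xi=H/\Gamma_\xi$.

**Example 2.2 (Loxodromic groups).** Let $v$ be the squared distance from the axis. Its Hessian is positive definite off the axis. On the axis, the Hessian is non-negative with a one-dimensional kernel. So $v$ is a strictly $2$-convex exhaustion of $Y_\xi$. In the Kähler case it is therefore strictly plurisubharmonic.

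**Example 2.3 (Real parabolic groups).** Suppose that $H=\mathbb H^n$ and that $\Gamma_\xi$ is parabolic of rank $r$. By Bieberbach's theorem, there are upper half-space coordinates
$$(x,z,y)\in\mathbb R^r\times\mathbb R^{n-1-r}\times\mathbb R_+$$
in which $\Gamma_\xi$ preserves $|z|$ and $y$, and acts freely, properly and cocompactly on $\mathbb R^r$.

Write $g=g_x+g_z+g_y$ for the corresponding orthogonal splitting. A direct computation gives
$$\operatorname{Hess}y=y\,(g-2g_x-2g_z),\qquad\operatorname{Hess}\frac1y=\frac gy,\qquad\operatorname{Hess}\frac{|z|^2}y=\frac{|z|^2}y\,g+2y\,g_z .$$
For $A,a>0$, the function $v=y+(A|z|^2+a^2)/y$ exhausts $Y_\xi$, and
$$\operatorname{Hess}v=v\,g-2y\,g_x+2(A-1)\,y\,g_z .$$
We use two choices of the parameters.

(a) Suppose that $r\le k-2$. Every $k$-plane $W$ has $\operatorname{Tr}_Wg_x\le k$ and $\operatorname{Tr}_Wg_z\ge k-r-1\ge1$. Hence $v$ is strictly $k$-convex for $A=k+1$.

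(b) For any $r$, take $A=1$. Then $v$ is strictly convex outside
$$N_a=\{y^2\ge|z|^2+a^2\}.$$
Its critical set in $Y_\xi$ is the compact flat manifold $S=\{z=0,\ y=a\}/\Gamma_\xi$. This is a transversally non-degenerate minimum contained in $N_a/\Gamma_\xi$.

**Example 2.4 (Complex parabolic groups).** Suppose that $H=\mathbb H^n_{\mathbb C}$, that $\Gamma_\xi$ is parabolic, and that $\delta<2$. Then $Y_\xi$ has a strictly plurisubharmonic exhaustion. This result is due to Sarem [Sar], and we include a proof.

Use the Siegel domain $\{h>0\}$, where $h=\operatorname{Im}w-|z|^2$. The group acts by maps
$$(z,w)\mapsto\big(Uz+b,\ w+2i\langle Uz,b\rangle+i|b|^2+t\big),$$
where $U$ is unitary and $(b,t)$ lies in the Heisenberg group. We use Auslander's theorem in the form given in [AX]. After conjugation, a finite-index subgroup $\Gamma_0<\Gamma_\xi$ preserves a connected Lie subgroup $N$ of the Heisenberg group, and acts on it freely and cocompactly by left translations.

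Let $V\subset\mathbb C^{n-1}$ be the projection of $N$. The linear parts $U$ of the elements of $\Gamma_0$ fix $V$ pointwise.

Suppose that $\operatorname{Im}\langle\cdot,\cdot\rangle$ does not vanish on $V$. Then $\dim V\ge2$ and $N$ contains the centre. For large $T$, at least $cT^4$ elements of $\Gamma_0$ satisfy $|b|\le T$ and $|t|\le T^2$. They move the point $(0,i)$ by at most $2\log T+C$. This gives $\delta\ge2$, a contradiction.

Hence the Hermitian product is real on $V$. Write $z=z'+z''$, with $z'\in V\oplus iV$ and $z''$ orthogonal to that subspace. Set $\omega=w-i\,z'\cdot z'$, where the dot is the complex bilinear extension of the product on $V$. In these holomorphic coordinates $\Gamma_0$ acts by
$$(z',z'',\omega)\mapsto(z'+b,\ Uz'',\ \omega+t).$$
The vectors $(b,t)$ form a lattice in the totally real linear subspace $N\subset V\times\mathbb R$.

The squared Euclidean distance from this subspace is invariant and strictly plurisubharmonic, and it exhausts $\mathbb C^n/\Gamma_0$. Adding the invariant plurisubharmonic function $1/h$ gives an exhaustion of $H/\Gamma_0$. We sum its translates over $\Gamma_0\backslash\Gamma_\xi$ to obtain the required function.

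## 3. Barriers and the thin part

Let $\ell(x)=\inf_{\gamma\ne1}d(x,\gamma x)$. By the Margulis lemma, there is $\mu=\mu(n,\kappa)>0$ such that all non-trivial elements moving a given point by less than $\mu$ have the same fixed set in $\partial H$.

Fix $\varepsilon\in(0,\mu)$ and $\eta\in(0,1)$ so small that
$$(1-\eta)^2>\theta,\qquad\Lambda^2\varepsilon^2+2(1+s)(\eta+\Lambda\varepsilon)\le\tfrac12. \tag{3}$$
Define two disjoint invariant subsets of $H$:
$$T=\{\ell<\varepsilon\},\qquad B=\{\ell\ge\varepsilon,\ |df|\le1-\eta\}.$$
The set $T$ is open and $B$ is closed. The *label* of $x\in T$ is the fixed set of any non-trivial element moving $x$ by less than $\varepsilon$. It is locally constant on $T$.

### 3.1. The gradient of the potential

At a point of $B$ far from the orbit, the charges pull in different directions. Such a point lies close to many geodesics joining two charges, and we can count these. A similar count appears in finiteness criteria for the Bowen–Margulis measure [DOP].

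**Lemma 3.1.** *The function $f$ exhausts $B/\Gamma$.*

*Proof.* Let $x\in B$ satisfy $f(x)\le c$, and put $r=d(x,\Gamma o)$. We must bound $r$. We may assume that $r$ is large in terms of $\eta$. Then, at $x$,
$$\sum_{p,q}m_pm_q\,|d\rho_p-d\rho_q|^2=2\operatorname{Tr}Q\ge2\big(\tanh^2r-(1-\eta)^2\big)\ge\eta .$$
Since $|d\rho_p-d\rho_q|^2\le4$, the pairs $(p,q)$ with $|d\rho_p-d\rho_q|^2\ge\eta/2$ have total weight at least $\eta/8$.

For large $r$, each of these pairs subtends an angle of at least $\sqrt\eta/2$ at $x$. Comparison with the hyperbolic plane then gives $d(x,[p,q])\le D_0$, with $D_0$ depending only on $\eta$.

Moreover, $P(x)\ge e^{-sc}$, so the triangle inequality gives
$$m_pm_q\le4^se^{2sc}\,e^{-s\,d(p,q)} .$$
We translate each pair so that its first point is $o$, and obtain
$$\frac\eta8\le4^se^{2sc}\sum_{q\in\Gamma o}\nu(q)\,e^{-s\,d(o,q)},\qquad \nu(q)=\#\{\gamma:d(\gamma x,[o,q])\le D_0\}.$$

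The orbit $\Gamma x$ is $\varepsilon$-separated. By volume comparison, $\nu(q)\le C(1+d(o,q))$, with $C$ independent of $x$. Also, $\nu(q)=0$ when $d(o,q)<r-D_0$.

The right-hand side is therefore bounded by a constant times a tail of the series
$$\sum_q(1+d(o,q))\,e^{-s\,d(o,q)}.$$
This series converges because $s>\delta$. Hence $r$ is bounded. ∎

Where the charges pull in nearly the same direction, the flow shortens all short loops.

**Lemma 3.2.** *If $|df|(x)\ge1-\eta$ and $0<d(x,\gamma x)\le\varepsilon$, then*
$$\frac d{dt}\Big|_{t=0}d(\Phi_tx,\gamma\Phi_tx)<0 .$$

*Proof.* Let $\sigma:[0,l]\to H$ be the unit speed geodesic from $x$ to $\gamma x$, and let $\varphi=f\circ\sigma$. Since $\varphi(0)=\varphi(l)$, the derivative $\varphi'$ vanishes somewhere. Thus $|\varphi'|\le\Lambda\varepsilon$.

Along $\sigma$ we have $|df|\ge1-\eta-\Lambda\varepsilon$, and so $\operatorname{Tr}Q\le2(\eta+\Lambda\varepsilon)$. Lemma 2.1(2) and (3) now give $\varphi''\ge1/2$. By the first variation of length, the derivative in the statement is $\varphi'(0)-\varphi'(l)\le-l/2$. ∎

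### 3.2. The ends of the barriers

*Proof of Theorem 1.4.* Let $\widetilde R$ be the set of points $x\in H$ for which there is $t\ge0$ with
$$\Phi_tx\in T,\qquad \Phi_{[0,t]}(x)\cap B=\emptyset. \tag{4}$$
This set is open and invariant, and it contains $T$.

We first show that a flow line cannot leave $T$ while it avoids $B$. Suppose that it leaves for the first time at $t_1$, at a point $x_1\notin B$. Then $\ell(x_1)=\varepsilon$ and $|df|(x_1)>1-\eta$.

By discreteness, a single $\gamma\neq1$ has displacement less than $\varepsilon$ along the flow line at a sequence of times increasing to $t_1$. Its displacement at $x_1$ is $\varepsilon$. The derivative of its displacement at $t_1$ is thus non-negative, contrary to Lemma 3.2.

It follows that the label of $\Phi_tx$ is the same for all $t$ satisfying (4). We call it the label of $x$. It is equivariant. It is also locally constant on $\widetilde R$, because (4) is an open condition on $x$.

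Let $\widetilde R_\xi$ be the set of points with label $\xi$. Then $\gamma\widetilde R_\xi=\widetilde R_{\gamma\xi}$, so $\widetilde R_\xi/\Gamma_\xi$ is an open subset of both $X$ and $Y_\xi$. Choose one label $\xi_i$ from each orbit of labels, and put
$$R_i=\widetilde R_{\xi_i}/\Gamma_{\xi_i},\qquad Y_i=Y_{\xi_i},\qquad R=\bigcup_iR_i=\widetilde R/\Gamma .$$

It remains to prove that $f$ exhausts $X\setminus R$. Let $x\notin\widetilde R$ satisfy $f(x)\le c$. Let $\tau\in[0,\infty]$ be the first time at which its flow line meets $B$. Before time $\tau$ the flow line also avoids $T$, so $|df|>1-\eta$ along it. Hence
$$f(\Phi_tx)\le c-(1-\eta)^2t\qquad\text{for finite }t\le\tau. \tag{5}$$

On the other hand, Lemma 2.1(4) gives $f(\Phi_tx)\ge-\theta t-C_x$. By (3), $\tau$ is finite.

The point $\Phi_\tau x$ projects to $K_c=(B\cap\{f\le c\})/\Gamma$, which is compact by Lemma 3.1. Now (5) yields
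$$\tau\le(1-\eta)^{-2}\big(c-\min_{K_c}f\big).$$
So $x$ projects into a fixed bounded neighbourhood of $K_c$. ∎

### 3.3. Exhaustions

In this subsection $H$ is real or complex hyperbolic space, so that $f$ is smooth. We patch $f$ with functions from the elementary quotients, using the usual regularized maximum.

**Proposition 3.3.** *There is $t_0\in\mathbb R$ with $\{f<t_0\}\subset R$ for which the following holds. Given smooth exhaustions $v_i:Y_i\to[0,\infty)$, there is a smooth exhaustion $F$ of $X$ with these properties.*

1. *The function $F-v_i$ is constant on $R_i\cap\{f<t_0\}$.*
2. *At each point of $R_i$, there are $\alpha,\beta\ge0$, not both zero, with $\operatorname{Hess}F\ge\alpha\operatorname{Hess}f+\beta\operatorname{Hess}v_i$.*
3. *At each point outside $R$, there is $\alpha>0$ with $\operatorname{Hess}F\ge\alpha\operatorname{Hess}f$.*

*Proof.* Let $R'=\{x:d(x,X\setminus R)>1\}$ and $R_i'=R'\cap R_i$. A ball of radius $1/2$ that meets $R_i'$ lies in $R_i$. So the sets $R_i'$ form a locally finite family, and $\overline{R_i'}\subset R_i$.

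Since $f$ is $1$-Lipschitz, Theorem 1.4 shows that it exhausts $X\setminus R'$. Choose $t_0$ below its infimum on that set.

Index the sets by positive integers, and put $w=v_i+i+3$ on $R_i$. As $f$ exhausts $\partial R'$, there is a smooth convex function $\chi:\mathbb R\to(0,\infty)$ with
$$\chi'>0,\qquad\chi(t_0)\le1,\qquad\chi(f)\ge w+2\ \text{ on }\partial R' .$$
Let $\vartheta$ be a smooth convex function with $\vartheta(t)=|t|$ for $|t|\ge1$. Define $F=\chi(f)$ outside $R'$, and
$$F=\tfrac12\big(\chi(f)+w+\vartheta(\chi(f)-w)\big)\qquad\text{on }R' .$$

The two definitions agree near $\partial R'$. On $\{f<t_0\}$ we have $F=w$. The Hessian inequalities follow from $|\vartheta'|\le1$, $\vartheta''\ge0$ and $\chi''\ge0$.

Finally, $F\ge\chi(f)$ everywhere, and $F\ge v_i+i$ on $R_i'$. Hence $\{F\le c\}$ lies in the union of a sublevel set of $f$ in $X\setminus R'$ and the projections of the finitely many compact sets $\{v_i\le c\}$ with $i\le c$. It is therefore compact. ∎

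## 4. Barriers for groups of small critical exponent

### 4.1. Geometric finiteness

Assume that $\delta<s<1$. By Lemma 2.1(2), the function $f$ is strictly $2$-convex. The logarithmic derivative of the area of a $2$-plane $W$ carried by the flow is $-\operatorname{Tr}_W\operatorname{Hess}f$. Hence
$$|d\Phi_t(w_1\wedge w_2)|\le e^{-(1-s)t}\,|w_1\wedge w_2|\qquad(t\ge0). \tag{6}$$
We use this to show that the components of the sublevel sets confine geodesics, up to a bounded error.

**Lemma 4.1.** *Let $\Omega$ be a component of $\{f<c\}\subset H$, and let $U$ be its open $1$-neighbourhood, with path metric $d_U$. For $x,y\in\Omega$,*
$$d_U(x,y)\le L\,d(x,y)+1,\qquad L=2+\frac8{1-s}.$$

*Proof.* By smoothing Lipschitz functions, we find $u\in C^\infty(U)$ with $|du|\le2$ and $|u-d_U(x,\cdot)|\le1/2$. In the same way, we find a smooth $\psi:H\to[0,1]$ which equals $1$ on $\Omega$, is supported in $U$, and satisfies $|d\psi|\le4$.

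The form $\beta=\psi\,du$, extended by zero, satisfies
$$|\beta|\le2,\qquad|d\beta|\le8,\qquad d\beta=0\ \text{ on }\Omega .$$
Let $\sigma$ be the geodesic from $x$ to $y$, and let $\alpha$ be a smooth path from $x$ to $y$ in $\Omega$. The cycle $\sigma-\alpha$ bounds a smooth $2$-chain $\Sigma$ in $H$. It also bounds the sum of $\Phi_t\Sigma$ and the suitably oriented chains swept out by $\sigma$ and $\alpha$ up to time $t$.

The chain swept out by $\alpha$ stays in $\Omega$, where $d\beta$ vanishes. The chain swept out by $\sigma$ has area element
$$|d\Phi_{t'}(\nabla f\wedge\sigma')|\le e^{-(1-s)t'}$$
at time $t'$, by (6). Stokes' theorem therefore gives
$$\Big|\int_\sigma\beta-\int_\alpha\beta\Big|\le8e^{-(1-s)t}\operatorname{Area}(\Sigma)+\frac8{1-s}\,d(x,y).$$
Let $t\to\infty$. Since $\int_\alpha\beta=u(y)-u(x)$ and $|\int_\sigma\beta|\le2d(x,y)$, we obtain $u(y)-u(x)\le L\,d(x,y)$. The lemma follows. ∎

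**Proposition 4.2.** *There is $D=D(s)$ such that every geodesic segment with endpoints in a component $\Omega$ of $\{f<c\}\subset H$ stays within distance $D$ of $\Omega$.*

*Proof.* We follow the standard proof of the stability of quasi-geodesics. Let $x,y\in\Omega$, and let $z\in[x,y]$ maximize the distance from $\Omega$. Call this distance $r$. We may assume $r\ge2$.

Let $x'\in[x,z]$ be at distance $2r$ from $z$, and choose $x''\in\Omega$ with $d(x',x'')\le r+1$. If $d(x,z)<2r$, take $x'=x''=x$ instead. Define $y'$ and $y''$ in the same way. Then $d(x'',y'')\le6r+2$.

Join $x'$ to $x''$ and $y''$ to $y'$ by geodesics. Join $x''$ to $y''$ inside $U$, using Lemma 4.1. The resulting path stays at distance at least $r-1$ from $z$, and its length is at most
$$l=2r+4+L(6r+2).$$

In a space with $\delta_0$-slim triangles, a geodesic lies within $\delta_0\log_2l+1$ of any path of length at most $l$ with the same endpoints [BH, III.H.1.6]. Here $\delta_0$ is universal, because $\sec\le-1$. Hence $r-1\le\delta_0\log_2l+1$, which bounds $r$ in terms of $L$. ∎

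We also need the following generalization of a theorem of Bonahon.

**Theorem 4.3 (Kapovich and Liu [KL]).** *A discrete torsion-free group of isometries of $H$ is geometrically infinite if and only if $H/\Gamma$ contains a sequence of closed geodesics that escapes every compact set.*

*Proof of Theorem 1.1.* Let $\gamma_1,\dots,\gamma_m$ generate $\Gamma$. For large $c$, the component $\Omega$ of $\{f<c\}$ containing $o$ also contains every $\gamma_jo$. It is then $\Gamma$-invariant.

The axis of a loxodromic element $\gamma$ is a limit of the segments $[\gamma^{-j}o,\gamma^jo]$. By Proposition 4.2, it lies within distance $D$ of $\Omega$. Put $c_1=c+D+1$, and let $\bar o$ be the image of $o$ in $X$. Since $f$ is $1$-Lipschitz, every closed geodesic of $X$ lies in the path component of $\{f\le c_1\}$ containing $\bar o$.

By Theorem 1.4, the set
$$K=\{\bar o\}\cup\big(\{f\le c_1\}\setminus R\big)$$
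is compact. So is $Z=\{f\le c_1\}\cap\{d(\cdot,K)=1\}$. As $Z\subset R$, it meets only finitely many of the disjoint open sets $R_i$.

Consider a closed geodesic at distance greater than $1$ from $K$. Follow a path in $\{f\le c_1\}$ from the geodesic towards $\bar o$, until it first meets $Z$. The geodesic and this path form a connected subset of $R$. So the geodesic lies in one of the finitely many $R_i$ that meet $Z$.

Each $R_i$ contains at most one closed geodesic, up to iteration. Indeed, a lift of such a geodesic has constant label. The loxodromic element translating along the lift preserves this label, so the label is the pair of endpoints of the lift.

Thus all but finitely many primitive closed geodesics meet the closed $1$-neighbourhood of $K$. By Theorem 4.3, $\Gamma$ is geometrically finite.

A parabolic element $\gamma$ satisfies $d(o,\gamma^jo)\le2\log j+C$, because horospherical lengths contract at least as fast as $e^{-t}$. Its presence forces $\delta\ge1/2$. Hence, if $\delta<1/2$, the group has no parabolic elements and is convex cocompact.

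Finally, a finitely generated Kleinian group has a torsion-free subgroup of finite index, by Selberg's lemma. Passing to this subgroup changes neither $\delta$ nor the two conclusions. ∎

### 4.2. Cohomological dimension

Recall that $H^*(\Gamma,\Pi;M)$ is the cohomology of a $K(\Gamma,1)$ relative to a disjoint union of classifying spaces of the members of $\Pi$. The dimension $\operatorname{cd}(\Gamma,\Pi)$ is the supremum of the degrees in which this is non-zero for some module $M$.

*Proof of Theorem 1.2.* Put $k=\lfloor\delta\rfloor+2$ and choose $s\in(\delta,k-1)$. Then $f$ is strictly $k$-convex. Let $t_0$ be given by Proposition 3.3.

Consider a maximal parabolic subgroup $\Gamma_\xi$ of rank $r\ge k-1$, with the coordinates of Example 2.3. Let $(x,z,y)\in N_a$, with $a$ large. At least $cy^r$ points $p\in\Gamma_\xi o$ have $\mathbb R^r$-coordinate within $y$ of $x$. Since $|z|\le y$, each of them satisfies $\cosh d((x,z,y),p)\le Cy$. Hence
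$$P\ge c'\,y^{r-s}\qquad\text{on }N_a .$$

As $r>s$, we can choose $a$ so large that $f<t_0$ on $N_a$. Then $N_a\subset\widetilde R$. The set $N_a$ is connected and $\Gamma_\xi$-invariant, so its label is $\xi$. Thus $N_a/\Gamma_\xi$ is a closed subset of $X$ contained in the corresponding $R_i$.

We now choose the functions $v_i$:

- for loxodromic labels, we use Example 2.2;
- for parabolic labels of rank at most $k-2$, we use Example 2.3(a);
- for parabolic labels of rank at least $k-1$, we use Example 2.3(b), with $a$ as above.

Proposition 3.3 gives an exhaustion $F$ of $X$. It is strictly $k$-convex outside the locally finite family of sets $N_a/\Gamma_\xi$. Near each of these sets it equals $v_i$ up to a constant. Its only critical points there form the non-degenerate local minimum $S_i$, which is a $K(\Gamma_\xi,1)$.

Perturb $F$ away from these sets, slightly in the strong $C^2$ topology, so that all other critical points become non-degenerate. Strict $k$-convexity persists, so these points have index at most $k-1$. By Morse–Bott theory, $X$ is obtained from $\bigsqcup_iS_i$, up to homotopy, by attaching cells of dimension at most $k-1$.

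Let $\Pi'$ represent the maximal parabolic subgroups of rank at least $k-1$. We have proved that
$$H^q(\Gamma,\Pi';M)=0\qquad\text{for all }q\ge k\text{ and all }M .$$

It remains to pass from $\Pi'$ to $\Pi$. If $k\ge3$, then $\Pi$ is obtained from $\Pi'$ by adding subgroups $G$ of cohomological dimension at most $k-2$. The exact sequence
$$\prod_GH^{q-1}(G;M)\to H^q(\Gamma,\Pi;M)\to H^q(\Gamma,\Pi';M)$$
gives $\operatorname{cd}(\Gamma,\Pi)\le k-1\le\delta+1$.

If $k=2$, then $\delta<1$. A parabolic group of rank $r$ has exponent $r/2$, so $\Pi$ is empty and every $S_i$ is a circle. Then $X$ has the homotopy type of a graph, and $\Gamma$ is free. ∎

### 4.3. Stein quotients

*Proof of Theorem 1.3.* Choose $s\in(\delta,2)$. By Lemma 2.1(3), the function $f$ is strictly plurisubharmonic. Examples 2.2 and 2.4 provide non-negative, strictly plurisubharmonic exhaustions $v_i$ of all the $Y_i$.

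Apply Proposition 3.3, and take the trace of its Hessian inequalities on complex lines. This shows that $F$ is a smooth strictly plurisubharmonic exhaustion of $X$. By Grauert's theorem [Gra], a complex manifold with such an exhaustion is Stein. ∎
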